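\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Prob}{\mathsf{Pr}}
\newcommand{\Exp}{\mathsf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\lab}{\mathsf{label}}
\newcommand{\cost}{\mathsf{cost}}

\title{\Large Recursive Greedy is Nearly Optimal for Directed Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much time is needed to approximate the directed Steiner tree problem. Here we are given a directed graph with $N$ vertices, edge costs, a root and $K$ terminals, and we would like to connect the root to every terminal as cheaply as possible. The recursive greedy algorithm of Charikar et al.\ achieves any ratio $\alpha\ge\log^4N$ in time $N^{O(d)}$, where $d=\lceil\log N/\log\alpha\rceil$. This tradeoff has stood since 1998.

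Our main result is that its exponent is optimal up to a factor of $O(\log d)$: under the Exponential Time Hypothesis, ratio $\alpha$ requires time $N^{\Omega(d/\log d)}$. In particular, a $K^{\epsilon}$-approximation requires time $N^{\Omega(1/(\epsilon\log(1/\epsilon)))}$, and a polylogarithmic approximation requires time $N^{\Omega(\log N/(\log\log N)^2)}$. The reduction is elementary and does not use the PCP theorem.

For graphs with $L$ layers we obtain a lower bound of $N^{\Omega(L)}$, which matches the known algorithms up to the constant in the exponent. In addition, we treat unit edge costs, and algorithms that are allowed to leave most of the terminals unconnected.
\end{abstract}

\section{Introduction}

Many networks have to deliver the same data from one source to a large number of receivers. A link is paid for once, however many receivers lie behind it, and the two directions of a link may have very different prices. The cheapest way to serve all receivers is then a directed Steiner tree. The same problem contains set cover, group Steiner tree and non-metric facility location as special cases, and this has made it one of the basic problems of network design.

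For most problems of this kind we know a fixed polynomial time algorithm, and the only issue is its approximation ratio. Directed Steiner tree behaves differently. The known algorithms come with a parameter, and each improvement of the ratio is paid for in the exponent of the running time. It is natural to ask \emph{how much of this running time is really necessary}.

Formally, in the \emph{directed Steiner tree} problem (DST) we are given a directed graph with $N$ vertices and non-negative edge costs, a root $s$, and $K$ terminals. The goal is to find a subgraph of minimum cost that contains a path from $s$ to each terminal. Building on the height reduction of Zelikovsky \cite{Zel} (see also \cite{HRZ}), Charikar et al.\ \cite{Charikar} developed the \emph{recursive greedy} algorithm. For every integer $i$ it gives an $O(i^3K^{1/i})$-approximation in time $N^{O(i)}$. Thus any ratio $\alpha$ with $\log^4N\le\alpha\le N$ can be achieved in time $N^{O(d)}$, where
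\[
 d=\frac{\log N}{\log\alpha}.
\]
(All logarithms are to base $2$.) Whether a polylogarithmic ratio is possible in polynomial time remained open for over twenty-five years. Very recently, Azar, Panigrahi and Vardi \cite{APV} ruled this out under an exponential time assumption. Their result leaves room for much faster algorithms than recursive greedy. For example, it does not exclude a $K^\epsilon$-approximation in time $N^{O(1/\sqrt\epsilon)}$, or a polylogarithmic approximation in time $N^{O((\log N)^{3/4})}$.

We show that no such algorithms exist, assuming the Exponential Time Hypothesis (ETH) \cite{IP}. For the whole range of ratios, from $\log N$ to a small power of $N$, an $\alpha$-approximation requires time
\[
 N^{\Omega(d/\log d)}.
\]
The precise statement is Theorem~\ref{thm:main}. The following table lists the exponent of $N$ in the running time for three ratios of interest.

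\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|l|l}
Ratio & Upper bound \cite{Charikar} & Our lower bound\\ \hline
$N^\epsilon$ & $O(1/\epsilon)$ & $\Omega\big(1/(\epsilon\log(1/\epsilon))\big)$\\
$2^{(\log N)^\gamma}$, \ $0<\gamma<1$ & $O\big((\log N)^{1-\gamma}\big)$ & $\Omega\big((\log N)^{1-\gamma}/\log\log N\big)$\\
$(\log N)^a$, \ constant $a\ge4$ & $O(\log N/\log\log N)$ & $\Omega\big(\log N/(\log\log N)^2\big)$
\end{tabular}
\end{center}

In general graphs a factor of $\log d$ remains between the two exponents, and we do not know how to remove it. When the running time is measured against the number of layers of the graph, our exponent is tight up to a constant.

\subsection{Related Work on Algorithms}

The best ratio known in quasi-polynomial time is $O(\log^2K/\log\log K)$. It is due to Grandoni, Laekhanukit and Li \cite{GLL}, and to Ghuge and Nagarajan \cite{GN}. For graphs with $L$ layers, Rothvo{\ss} \cite{Rothvoss} obtains a randomized $O(L\log K)$-approximation in time $N^{O(L)}$ from the Lasserre hierarchy, and Friggstad et al.\ \cite{Friggstad} show that linear programming hierarchies suffice. The natural flow relaxation is much weaker. Zosin and Khuller \cite{ZK} show that its integrality gap is $\Omega(\sqrt K)$, and Li and Laekhanukit \cite{LL} show that the gap is polynomial in $N$.

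\subsection{Related Work on Hardness}

Halperin and Krauthgamer \cite{HK} prove that a ratio of $\log^{2-\epsilon}K$ is impossible unless NP has zero-error quasi-polynomial time algorithms. This was sharpened in \cite{GLL} under stronger assumptions. These results limit the ratio that can be reached in quasi-polynomial time, but say nothing about the time needed for larger ratios.

The closest work to ours is that of Azar, Panigrahi and Vardi \cite{APV}. They assume Almost-ETH, which is weaker than ETH. They exclude a ratio of $2^{c(\log N/\log\log N)^{5/9}}$ in polynomial time, and a ratio of $2^{(\log N)^c}$ in time $N^{(\log N)^c}$, for some constant $c>0$. They also give a tradeoff between time and ratio.

We take several ideas from their paper. A path assigns the variables of a formula one block at a time, and remembers only a short label of each block. Terminals carry guesses about the assignment, and a label can point out a wrong guess. Edge costs shrink with the share of terminals that a branch serves, each terminal has a private edge from the root, and the analysis charges terminals to edges.

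Their labels are queries and answers of a private information retrieval scheme, and have length at least $B^{1/3}$ for a block of $B$ variables. With such labels the exponent in the lower bound cannot exceed $O((\log N)^{2/3})$. Our reduction differs in two ways. First, we need no information retrieval. Our label simply lists the wrong guesses, and it is binding because a random set of guesses is rarely wrong much more than half of the time. (A similar large deviation effect drives the integrality gap in \cite{LL}.) Second, a path reads every block twice, the second time in reverse order. This lets us replace the PCP theorem by a standard polynomial fingerprint \cite{Lipton}, and so we avoid the polylogarithmic loss that would destroy the bound for constant $\epsilon$.

\subsection{Our Contributions}

We obtain the following results.
\begin{itemize}
\item A reduction from 3-SAT with $m$ clauses to DST which, for a parameter $h$, produces $N=2^{O(m/h)}$ vertices and a gap of $N^{\Omega(1/(h\log h))}/O(h)$ (Section~\ref{sec:reduction}).
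\item A lower bound of $N^{\Omega(d/\log d)}$ on the time needed for ratio $N^{1/d}$ (Section~\ref{sec:time}).
\item A tight lower bound of $N^{\Omega(L)}$ for graphs with $L$ layers, and extensions of the main bound to unit costs and to outliers (Section~\ref{sec:ext}).
\end{itemize}

\section{A Reduction from 3-SAT to Directed Steiner Tree}
\label{sec:reduction}

We begin this section with a simple reduction that has a large gap but too many vertices. We then shrink the graph by replacing blocks with labels.

Let $h\ge2$ be an integer and let $B$ be a multiple of $3$. Let $\varphi$ be a formula with at most $hB/3$ clauses, each with three occurrences of variables. By repeating clauses we may assume that there are exactly $hB/3$. Split them into $h$ groups of equal size, so that each group contains $B$ occurrences. A \emph{block} for group $i$ is a vector $X\in\{0,1\}^B$ that gives a value to the variable in each of these occurrences. Different occurrences of a variable may receive different values. Let $\cX_i$ be the set of blocks that satisfy all clauses of group $i$.

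Blocks $X_1\in\cX_1,\dots,X_h\in\cX_h$ together give a value $z_o$ to each occurrence $o$. They describe a satisfying assignment exactly when $z_o=z_{o'}$ for any two consecutive occurrences $o,o'$ of the same variable. Number these pairs $(o_1,o'_1),\dots,(o_q,o'_q)$, where $q\le hB$. Let $\F$ be the field with $2^B$ elements. Collecting the terms that belong to each group, we can write
\begin{equation}\label{eq:finger}
 \sum_{e=1}^{q}(z_{o_e}+z_{o'_e})\,r^e=\sum_{i=1}^h f_i(X_i,r),\qquad r\in\F,
\end{equation}
where $f_i(X_i,r)$ is the sum of the terms $z_or^e$ with $o$ in group $i$. We call this sum the \emph{fingerprint} of the blocks at $r$. It is a polynomial in $r$ of degree at most $hB$. Since $\F$ has characteristic $2$, it is the zero polynomial exactly when all the pairs agree. We have shown the following.

\begin{lemma}\label{lem:finger}
If $\varphi$ is satisfiable, there are blocks $X_i\in\cX_i$ whose fingerprint is zero for every $r\in\F$. Otherwise, for every choice of blocks $X_i\in\cX_i$, the fingerprint is zero for at most $hB$ values of $r$.
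\end{lemma}

We will also use Hoeffding's inequality \cite{Hoeffding}. If $Z$ is a sum of at most $t$ independent $0/1$ variables, then each of the events $Z\ge\Exp[Z]+a$ and $Z\le\Exp[Z]-a$ has probability at most $e^{-2a^2/t}$.

\subsection{Simple Reduction}

Create a terminal for every $r\in\F$ and a vertex for every tuple of blocks $(X_1,\dots,X_h)$. The root has an edge of cost $1$ to each tuple. A tuple has an edge of cost $0$ to each $r$ at which its fingerprint is zero. By Lemma~\ref{lem:finger}, the optimum is $1$ if $\varphi$ is satisfiable, and no solution costs less than $2^B/(hB)$ otherwise. However, the graph has $2^{\Theta(hB)}$ vertices, and we are aiming for $2^{O(B)}$.

\subsection{Why a Running Sum is Not Enough}

The fingerprint can be computed with little memory. We could let a path branch on $r$ first, and then choose $X_1,\dots,X_h$ one at a time, remembering only $r$ and the partial sum in (\ref{eq:finger}). This graph has $h\cdot2^{O(B)}$ vertices. Unfortunately, each $r$ can now use its own blocks at no extra cost, and the instance falls apart into shortest path problems. The blocks have to be \emph{paid for before} $r$ is chosen, but they are \emph{used after} $r$ is chosen, and we cannot afford to remember them in between.

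\subsection{Main Reduction}

Set
\[
 D=\lceil48h\log h\rceil,\qquad \ell=\lceil48B/D\rceil,\qquad \delta=2^{\,1-\lfloor\ell/512\rfloor}.
\]
We assume from now on that $B\ge49h\log h$. Then
\begin{equation}\label{eq:params}
 96\le D\le49h\log h\le B,\qquad \ell\le B,\qquad 48B\le\ell D\le49B.
\end{equation}
Moreover,
\begin{equation}\label{eq:delta}
 2e^{-\ell/512}\le\delta \qquad\text{and}\qquad \frac{hB}{2^B}\le\frac{B^2}{2^B}\le2^{-B/2}\le\delta.
\end{equation}

A path from the root to a terminal goes through three phases.
\begin{enumerate}
\item \emph{Committing.} For $i=1,\dots,h$, the path pays for a block $X_i$, moves to one of its labels $\rho_i$, and forgets $X_i$.
\item \emph{Branching.} The path chooses $r\in\F$.
\item \emph{Opening.} For $i=h,\dots,1$, the path pays for a block $Y_i$ and adds $f_i(Y_i,r)$ to a running sum. It then trades $\rho_i$ for one coordinate of the name of a terminal. Which coordinates are available depends on $\rho_i$ and $Y_i$.
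\end{enumerate}
Nothing in the graph forces $Y_i=X_i$. Instead, we design the labels so that paths with $Y_i\ne X_i$ almost all crowd into a small set of terminals. We next describe the labels, then the graph, and finally the analysis.

\subsection{Labeling the Blocks}

We encode each $X\in\{0,1\}^B$ as a binary table with $\ell$ rows and $D$ columns, and write $X[j,x]$ for the entry in row $j$ and column $x$. The encoding has the following property.
\begin{description}
\item[(P)] If $X\ne Y$ and $J$ is a set of at least $\ell/3$ rows, then the tables of $X$ and $Y$ differ in at least $|J|D/4$ entries of the rows in $J$.
\end{description}
Such an encoding can be found greedily in time $2^{O(B)}$ (see Appendix~\ref{app:code}).

A \emph{test} is a sequence $\tau=((x_1,\beta_1),\dots,(x_\ell,\beta_\ell))$ with $x_j\in\{1,\dots,D\}$ and $\beta_j\in\{0,1\}$. We think of $\beta_j$ as a guess for the entry $X[j,x_j]$. The guess is \emph{wrong for $X$} if $\beta_j\ne X[j,x_j]$. Let $T$ be the set of all $(2D)^\ell$ tests. In this subsection, probabilities refer to a uniformly random $\tau\in T$.

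A \emph{label} $\rho$ is a test in which some of the pairs have been replaced by a blank. Let $|\rho|$ be the number of pairs that remain. We say that $\rho$ \emph{fits} $X$ if all remaining guesses are wrong for $X$, and that $\rho$ is \emph{balanced} if
\[
 15\ell/32\le|\rho|\le17\ell/32 .
\]
Let $R(X)$ be the set of balanced labels that fit $X$. Let $\lab(X,\tau)$ be the label that keeps exactly those guesses of $\tau$ that are wrong for $X$. Define
\[
 C(X,\rho)=\{\tau\in T:\lab(X,\tau)=\rho\},\qquad
 U(X)=\{\tau\in T:\lab(X,\tau)\text{ is not balanced}\}.
\]
We call $C(X,\rho)$ a \emph{cell}. It is empty unless $\rho$ fits $X$. If $\rho$ does fit, a test belongs to the cell when it agrees with $\rho$ in the non-blank rows and guesses correctly in the blank rows. These events are independent across rows, and have probabilities $1/(2D)$ and $1/2$ respectively. So the cell has probability
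\[
 p(\rho)=2^{-\ell}D^{-|\rho|},
\]
which does not depend on $X$. Also, the number of wrong guesses is a sum of $\ell$ independent fair bits. By Hoeffding's inequality and (\ref{eq:delta}), $\Prob(U(X))\le2e^{-2\ell/32^2}\le\delta$. This gives the following lemma.

\begin{lemma}\label{lem:cells}
For every $X$, the cells $C(X,\rho)$ with $\rho\in R(X)$ partition $T\setminus U(X)$, and each has probability $p(\rho)$. In particular, $\sum_{\rho\in R(X)}p(\rho)\le1$. Moreover, $\Prob(U(X))\le\delta$.
\end{lemma}

Now suppose that a label of $X$ is used with another block $Y$. The cell $C(Y,\rho)$ can be just as large as $C(X,\rho)$. However, $\rho$ already lists about as many guesses that are wrong for $X$ as a typical test has. A test in $C(Y,\rho)$ has further wrong guesses wherever a blank row hits a difference between $X$ and $Y$. Hence nearly all of this cell lies in $U(X)$, a small set that depends neither on $Y$ nor on $\rho$.

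\begin{lemma}\label{lem:bind}
If $\rho\in R(X)$ and $Y\ne X$, then $\Prob\big(C(Y,\rho)\setminus U(X)\big)\le\delta\,p(\rho)$.
\end{lemma}
\begin{proof}
We may assume that $\rho$ fits $Y$, since otherwise the cell is empty. Condition on $\tau\in C(Y,\rho)$, an event of probability $p(\rho)$. Let $J$ be the set of blank rows of $\rho$. Since $\rho$ is balanced, $|J|\ge15\ell/32\ge\ell/3$. Under the conditioning, the columns $x_j$ for $j\in J$ are independent and uniform, and $\beta_j=Y[j,x_j]$. Let
\[
 Z=\big|\{j\in J: X[j,x_j]\ne Y[j,x_j]\}\big| .
\]
This is a sum of at most $\ell$ independent $0/1$ variables. By (P), $\Exp[Z]\ge|J|/4\ge15\ell/128$.

Since $\rho$ fits $X$, exactly $|\rho|+Z$ guesses of $\tau$ are wrong for $X$. If $\tau\notin U(X)$, then $|\rho|+Z\le17\ell/32$, and hence
\[
 Z\le\ell/16\le\Exp[Z]-\ell/32 .
\]
By Hoeffding's inequality, this has conditional probability at most $e^{-\ell/512}\le\delta$.
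\end{proof}

\subsection{Building the Graph}

We write $\rho_{\le i}$ for a sequence $(\rho_1,\dots,\rho_i)$ of balanced labels, and $\tau_{>i}$ for a sequence $(\tau_{i+1},\dots,\tau_h)$ of tests. The notation $\rho_{<i}$ and $\tau_{\ge i}$ is analogous. We put $p(\rho_{\le i})=\prod_{j\le i}p(\rho_j)$, where an empty product is $1$. The graph has the following vertices, for all choices of labels, tests, and $r,\sigma\in\F$:
\[
\begin{array}{ll}
 a(\rho_{\le i}) & 0\le i\le h,\\[2pt]
 u(\rho_{<i};X) & 1\le i\le h,\ X\in\cX_i,\\[2pt]
 b(\rho_{\le i};r,\sigma;\tau_{>i}) & 0\le i\le h,\\[2pt]
 v(\rho_{\le i};r,\sigma;\tau_{>i};Y)\qquad & 1\le i\le h,\ Y\in\cX_i .
\end{array}
\]
The root is $s=a(\emptyset)$. The terminals are the vertices $b(\emptyset;r,0;\tau_{>0})$. We identify a terminal with the tuple $(r,\tau_1,\dots,\tau_h)$, so that $K=|\F|\,|T|^h$. There are six kinds of edges.
\begin{description}
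\item[(E1)] A \emph{commit edge of stage $i$} goes from $a(\rho_{<i})$ to $u(\rho_{<i};X)$. Its cost is $p(\rho_{<i})$.
\item[(E2)] For each $\rho_i\in R(X)$, an edge of cost $0$ goes from $u(\rho_{<i};X)$ to $a(\rho_{\le i})$.
\item[(E3)] For each $r\in\F$, an edge of cost $0$ goes from $a(\rho_{\le h})$ to $b(\rho_{\le h};r,0;\emptyset)$.
\item[(E4)] An \emph{opening edge of stage $i$} goes from $b(\rho_{\le i};r,\sigma;\tau_{>i})$ to $v(\rho_{\le i};r,\sigma;\tau_{>i};Y)$. Its cost is $p(\rho_{\le i})\,|T|^i/K$.
\item[(E5)] For each $\tau_i\in C(Y,\rho_i)$, an edge of cost $0$ goes from $v(\rho_{\le i};r,\sigma;\tau_{>i};Y)$ to
\[
 b\big(\rho_{<i};\,r,\ \sigma+f_i(Y,r);\,\tau_{\ge i}\big).
\]
\item[(E6)] A \emph{private edge} of cost $1/(2\delta K)$ goes from the root to each terminal.
\end{description}
The private edges make the instance feasible. The other edges arrange the vertices in $4h+2$ consecutive layers.

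We now count the vertices. For each $j$, the name of a vertex contains at most one of $\rho_j$ and $\tau_j$, and each of these has at most $(2D+1)^\ell$ values. Apart from these, the name contains at most three strings of $B$ bits. Since $h\ge2$, we have $2D+1\le100h^2\le h^9$. By (\ref{eq:params}) and the definition of $D$, we have $h\ell\le49B/(48\log h)$. Therefore $(2D+1)^{h\ell}\le2^{10B}$, and each layer has at most $2^{13B}$ vertices. As $4h+2\le2^B$, we can add isolated vertices to make the total exactly $2^{14B}$. The field $\F$ and all the edges can be found by exhaustive search. Thus we get the following lemma.

\begin{lemma}\label{lem:size}
The instance has $N=2^{14B}$ vertices, its costs are rationals with $O(\log N)$ bits, and it can be constructed in time $O(N^\kappa)$ for an absolute constant $\kappa\ge1$.
\end{lemma}

\subsection{Bounding the Optimum}

\subsubsection{Satisfiable Formulas}

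Let $X_1^*,\dots,X_h^*$ be blocks whose fingerprint is identically zero (Lemma~\ref{lem:finger}). Delete the private edges, and for every $i$ delete the commit and opening edges of stage $i$ whose block is not $X_i^*$. Buy all edges that are still reachable from the root.

Every label $\rho_j$ in a reachable vertex belongs to $R(X_j^*)$. By Lemma~\ref{lem:cells}, the commit edges of stage $i$ therefore cost at most
\[
 \prod_{j<i}\ \sum_{\rho\in R(X_j^*)}p(\rho)\le1 .
\]
In a reachable vertex $b(\rho_{\le i};r,\sigma;\tau_{>i})$ we have $\sigma=\sum_{j>i}f_j(X_j^*,r)$, which is determined by $r$. So we buy at most one opening edge for each choice of $\rho_{\le i}$, $r$ and $\tau_{>i}$. The opening edges of stage $i$ cost at most
\[
 |\F|\,|T|^{h-i}\cdot\frac{|T|^i}{K}\cdot\prod_{j\le i}\ \sum_{\rho\in R(X_j^*)}p(\rho)\le1 .
\]

Consider a terminal $(r,\tau_1,\dots,\tau_h)$ with $\tau_i\notin U(X_i^*)$ for all $i$, and put $\rho_i=\lab(X_i^*,\tau_i)$. Then $\rho_i\in R(X_i^*)$ and $\tau_i\in C(X_i^*,\rho_i)$. So we have bought a path that chooses $\rho_1,\dots,\rho_h$, then $r$, and then $\tau_h,\dots,\tau_1$. Its final sum is the fingerprint at $r$, which is $0$, and hence it ends at this terminal.

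By Lemma~\ref{lem:cells} and the union bound, at most $h\delta K$ terminals remain. Their private edges cost at most $h/2$. The total is at most $2h+h/2$, which proves the following lemma.

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, the optimum is at most $3h$.
\end{lemma}

\subsubsection{Unsatisfiable Formulas}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable, a subgraph $H$ connects the root to at most $2\delta K\cdot\cost(H)$ terminals.
\end{lemma}
\begin{proof}
By deleting edges we may assume that $H$ is an arborescence rooted at $s$. Every edge of $H$ then determines the entire path of $H$ that leads to it, including the blocks that the vertex names have forgotten. We charge each connected terminal to one edge of its path.

A terminal that is connected by its private edge is charged to this edge. Consider any other connected terminal $(r,\tau_1,\dots,\tau_h)$. Let $X_i$ and $Y_i$ be the blocks on the commit and opening edges of stage $i$ on its path, and let $\rho_1,\dots,\rho_h$ be the labels on the path. By the construction,
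\begin{equation}\label{eq:path}
 \rho_i\in R(X_i)\ \text{ and }\ \tau_i\in C(Y_i,\rho_i)\ \text{ for all } i,\qquad\text{and}\qquad\sum_{i=1}^hf_i(Y_i,r)=0 .
\end{equation}
If $Y_i\ne X_i$ for some $i$, we call the smallest such $i$ the \emph{first change}. The terminal is charged by one of three rules.
\begin{description}
\item[(R1)] If there is no change, charge the commit edge of stage $h$.
\item[(R2)] If the first change is $i$ and $\tau_i\in U(X_i)$, charge the commit edge of stage $i$.
\item[(R3)] If the first change is $i$ and $\tau_i\notin U(X_i)$, charge the opening edge of stage $i$.
\end{description}
Under each rule, a terminal charged to an edge of stage $i$ has $Y_j=X_j$ for all $j<i$. By (\ref{eq:path}), it satisfies
\begin{equation}\label{eq:prefix}
 \tau_j\in C(X_j,\rho_j)\qquad\text{for all } j<i .
\end{equation}
The charged edge determines these $X_j$ and $\rho_j$. So by Lemma~\ref{lem:cells}, condition (\ref{eq:prefix}) holds for only a $p(\rho_{<i})$ fraction of the sequences $(\tau_1,\dots,\tau_{i-1})$. We claim that each rule charges at most $\delta K\cost(e)$ terminals to any edge $e$.

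For (R1), the edge $e$ determines all of $X_1,\dots,X_h$. By (\ref{eq:path}), their fingerprint at $r$ is zero. By Lemma~\ref{lem:finger} and (\ref{eq:delta}), this holds for at most a $\delta$ fraction of the values $r$. Together with (\ref{eq:prefix}) for $i=h$, this leaves at most $\delta\,p(\rho_{<h})K=\delta K\cost(e)$ terminals.

For (R2), the edge $e$ determines $X_i$. By Lemma~\ref{lem:cells}, at most a $\delta$ fraction of the tests $\tau_i$ lie in $U(X_i)$. Together with (\ref{eq:prefix}), this leaves at most $\delta\,p(\rho_{<i})K=\delta K\cost(e)$ terminals.

For (R3), the edge $e$ determines $X_i$, $\rho_i$ and $Y_i$, and $Y_i\ne X_i$ if anything is charged to it. Since the stages are opened in reverse order, $e$ also determines $r$ and $\tau_{i+1},\dots,\tau_h$. The test $\tau_i$ lies in $C(Y_i,\rho_i)\setminus U(X_i)$, so by Lemma~\ref{lem:bind} it has at most $\delta\,p(\rho_i)|T|$ possible values. Together with (\ref{eq:prefix}), this leaves at most $\delta\,p(\rho_{\le i})|T|^i=\delta K\cost(e)$ terminals. This proves the claim.

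At most two rules apply to the same edge. A private edge $e$ is charged at most $1=2\delta K\cost(e)$ terminal. Hence every edge $e$ is charged at most $2\delta K\cost(e)$ terminals, and the lemma follows by summing over the edges of $H$.
\end{proof}

Putting Lemmas \ref{lem:size}, \ref{lem:yes} and \ref{lem:no} together gives the reduction.

\begin{theorem}\label{thm:reduction}
Let $h\ge2$, let $B\ge49h\log h$ be a multiple of $3$, and set
\[
 N=2^{14B},\qquad g=N^{1/(8000\,h\log h)} .
\]
Given a 3-CNF formula with at most $hB/3$ clauses, we can construct in time $O(N^\kappa)$ an instance of DST with $N$ vertices such that:
\begin{itemize}
\item if the formula is satisfiable, the optimum is at most $3h$;
\item otherwise, for every $\theta\in[0,1]$, connecting a $\theta$ fraction of the terminals costs at least $\theta g/8$.
\end{itemize}
\end{theorem}
\begin{proof}
Only the last bound needs a calculation. By Lemma~\ref{lem:no}, the cost is at least $\theta/(2\delta)\ge\theta\,2^{\ell/512}/8$. By (\ref{eq:params}),
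\[
 \frac{\ell}{512}\ge\frac{48B}{512\cdot49\,h\log h}\ge\frac{14B}{8000\,h\log h}=\log g . \qedhere
\]
\end{proof}

\section{The Tradeoff between Time and Approximation Ratio}
\label{sec:time}

We now choose $h$ according to the ratio that we wish to rule out. By the sparsification lemma of Impagliazzo, Paturi and Zane \cite{IPZ}, ETH implies that there is a constant $\eta>0$ such that no algorithm decides 3-SAT with $m$ clauses in time $O(2^{\eta m})$. We use ETH only in this form.

Call a function $\alpha(N)$ \emph{admissible} if it is integer valued, non-decreasing, computable in time $O(N)$, and at least $\max\{2,\log N\}$. The last condition costs nothing, since an algorithm with a smaller ratio also has ratio $\lceil\log N\rceil$. As before, let $d=d(N)=\log N/\log\alpha(N)$.

\begin{theorem}\label{thm:main}
Assuming ETH, there are constants $c>0$ and $d_0$ with the following property. Let $\alpha$ be admissible, with $d(N)\ge d_0$ for all large $N$. Then DST has no $\alpha(N)$-approximation algorithm with running time $O(N^{c\,d/\log d})$.
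\end{theorem}
\begin{proof}
Put $A=16000$, $c=\eta/(672A)$ and $\lambda=d/\log d$. Choose $d_0\ge4$ so that $d\ge d_0$ implies $\lambda\ge\max\{4A,\kappa/c\}$. Suppose that the algorithm exists.

For multiples $B$ of $3$, we regard $N=2^{14B}$, $\alpha$, $d$ and $\lambda$ as functions of $B$. Fix such a multiple $B_0\ge3$ with $d(B)\ge d_0$ for all $B\ge B_0$. For each $B\ge B_0$ we can compute an integer $h(B)$ with
\[
 2\le\frac{\lambda(B)}{2A}\le h(B)\le\frac{\lambda(B)}{A}.
\]
Given a formula with $m$ clauses, let $B\ge B_0$ be the smallest multiple of $3$ with $h(B)B\ge3m$, and put $h=h(B)$. We may assume that $m$ is large, so that $B-3\ge B_0$.

We first check the gap. Since $h\le d/(A\log d)$ and $\log h\le\log d$, we have $h\log h\le d/A$. Since $d\le\log N=14B$, this gives $49h\log h\le B$, and Theorem~\ref{thm:reduction} applies. It also gives $g\ge N^{2/d}=\alpha^2$. Moreover, $24h\le24d/A<\log N\le\alpha$. If the formula is satisfiable, the algorithm returns a solution of cost at most $3h\alpha$. Otherwise every solution costs at least $\alpha^2/8>3h\alpha$. So the algorithm decides the formula.

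We next bound the time. We have $B\le2(B-3)$, and $\alpha$ is non-decreasing, so $d(B)\le2d(B-3)$. The function $x/\log x$ is increasing for $x\ge4$, and at most doubles when $x$ doubles. Hence $\lambda(B)\le2\lambda(B-3)$ and $h(B)\le4h(B-3)$. By the minimality of $B$,
\[
 hB\le8\,h(B-3)\cdot(B-3)<24m .
\]
Finding $B$ and constructing the instance take time $O(N^\kappa)=O(N^{c\lambda})$. The total time is therefore of order
\[
 N^{c\lambda}=2^{14Bc\lambda}\le2^{28cA\,hB}\le2^{672cA\,m}=2^{\eta m},
\]
which contradicts ETH.
\end{proof}

The three rows of the table in the introduction are special cases. Note that $K\le N$, so a lower bound for a ratio stated in terms of $N$ also holds for the same ratio in terms of $K$.

\begin{corollary}
Assuming ETH, there is a constant $c'>0$ such that DST has none of the following:
\begin{enumerate}
\item an $N^\epsilon$-approximation in time $O\big(N^{c'/(\epsilon\log(1/\epsilon))}\big)$, for any sufficiently small fixed $\epsilon>0$;
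\item a $2^{(\log N)^\gamma}$-approximation in time $O\big(N^{c'(\log N)^{1-\gamma}/\log\log N}\big)$, for any fixed rational $\gamma\in(0,1)$;
\item a $(\log N)^a$-approximation in time $O\big(N^{c'\log N/(a(\log\log N)^2)}\big)$, for any fixed integer $a\ge1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Round each ratio up to an admissible function, increasing its logarithm by a factor of at most $2$ for large $N$. Then $d$ is within a factor of $2$ of $1/\epsilon$, of $(\log N)^{1-\gamma}$, and of $\log N/(a\log\log N)$, respectively. Apply Theorem~\ref{thm:main}.
\end{proof}

The reduction is deterministic. So all our lower bounds also hold for bounded-error randomized algorithms, under the randomized version of ETH.

\section{Extensions}
\label{sec:ext}

\subsection{Graphs with Few Layers}

An instance is \emph{$L$-layered} if its vertices lie in layers $0,\dots,L$, the root is in layer $0$, and every edge goes from one layer to the next. Recall that such instances have an $O(L\log K)$-approximation in time $N^{O(L)}$ \cite{Rothvoss,Friggstad}. In Theorem~\ref{thm:reduction} the factor $\log h$ affects only the gap, and not the number of layers. As a result, this running time is optimal up to the constant in the exponent, even for a polynomially large ratio.

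\begin{theorem}
Assuming ETH, there is a constant $c''>0$ such that for every sufficiently large fixed $L$, DST on $L$-layered instances has no $N^{1/(8000L\log L)}$-approximation in time $O(N^{c''L})$.
\end{theorem}
\begin{proof}
Let $h=\lfloor(L-1)/4\rfloor\ge L/8$. For a formula with $m$ clauses, where $m$ is large, let $B=3\lceil m/h\rceil$ and apply Theorem~\ref{thm:reduction}. Replace each private edge by a path of $4h+1$ edges with the same total cost. This adds at most $K\le2^{13B}$ vertices to each layer. Since $2(4h+2)\le2^B$, we can still pad to $N=2^{14B}$ vertices. The instance is now $L$-layered.

The gap is at least $g/(24h)$. Since $h\le L/4$ and $L$ is fixed, this exceeds $N^{1/(8000L\log L)}$ for large $m$. Also $N\le2^{42(m/h+1)}$, so $N^{c''L}=O(2^{336c''m})$. Take $c''=\eta/336$ and $L\ge\kappa/c''$. Then the construction and the assumed algorithm together decide the formula in time $O(2^{\eta m})$, contradicting ETH.
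\end{proof}

\subsection{Handling Unit Costs}

Theorem~\ref{thm:main} remains true if every edge has cost $1$. All costs in our instance are at most $1$; for the private edges this holds because $1/(2\delta)\le2^\ell\le K$. Replace each edge $e$ by a path of $\lfloor N\cost(e)\rfloor+1$ edges of unit cost, and pad the graph to $N^4$ vertices.

An arborescence of the original graph has fewer than $N$ edges. So the new optimum is at most $(3h+1)N\le4hN$ if the formula is satisfiable, and at least $Ng/8$ otherwise. The gap is at least $g/(32h)$, and the logarithm of the number of vertices has grown by a factor of $4$. The proof of Theorem~\ref{thm:main} now applies with $56B$ in place of $14B$, with $A=64000$ and $c=\eta/(2688A)$, and with a suitably larger $\kappa$.

\subsection{Steiner Trees with Outliers}

Suppose that the algorithm may drop terminals. We ask only that it connect a $1/\alpha$ fraction of them, at a cost of at most $\alpha$ times the optimum for connecting all of them. Theorem~\ref{thm:main} holds for such algorithms too. Take $A=24000$ in its proof, so that $g\ge\alpha^3$. On a satisfiable formula the algorithm pays at most $3h\alpha$. On an unsatisfiable formula, Theorem~\ref{thm:reduction} with $\theta=1/\alpha$ shows that it pays at least $\alpha^2/8>3h\alpha$. The rest of the proof is unchanged.

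\section{Conclusions}

Under ETH, the best exponent for approximating DST within $N^{1/d}$ lies between $\Omega(d/\log d)$ and $O(d)$, for all ratios from $\log^4N$ to a small power of $N$. The remaining factor has a single source in our construction. Each guess listed in a label takes about $\log D$ bits to write down, but improves the gap by only a constant factor. Labels without this overhead would show that the exponent of recursive greedy is optimal up to a constant. It is also possible that an algorithm can save this factor.

\appendix
\section*{Appendix}

\section{Construction of the Encoding}
\label{app:code}

We use the greedy argument of Gilbert \cite{Gilbert}. Say that two binary $\ell\times D$ tables \emph{conflict} if there is a set $J$ of at least $\ell/3$ rows in which they differ in fewer than $|J|D/4$ entries. Property (P) asks for $2^B$ tables, no two of which conflict.

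Fix one table and draw a second one uniformly at random. By (\ref{eq:params}), a set $J$ of at least $\ell/3$ rows contains $t=|J|D\ge16B$ entries. The number of differences among them is a sum of $t$ independent fair bits. By Hoeffding's inequality, it is below $t/4$ with probability at most $e^{-t/8}\le e^{-2B}$. There are at most $2^\ell\le2^B$ sets $J$. Hence a fixed table conflicts with at most a $2^Be^{-2B}$ fraction of all tables.

Now choose the tables one at a time. As long as fewer than $2^B$ have been chosen, the fraction of tables that conflict with a chosen one is less than $(4/e^2)^B<1$. So another table is always available. There are at most $2^{49B}$ tables, and a conflict can be checked in time $2^{O(B)}$. The whole construction therefore takes time $2^{O(B)}$.

\end{document}
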